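# Translation invariance of all Gibbs states of the $\Phi^4_3$ model

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that every Gibbs state of the continuum $\Phi^4_3$ model is translation invariant, for every coupling constant and every mass. No symmetry or monotonicity is required of the boundary conditions. In the two-phase region this means that no boundary condition can localise an interface, in contrast with the three-dimensional Ising model. The proof conditions the field on noisy block averages along a system of walls. At all temperatures the conditioned field has a mass gap inside the walls, so the cells between them decouple. In each cell, a lattice version of the relativistic spectral condition bounds the entropy cost of a shear by the area of the walls rather than by the volume of the cell. This gains one dimension in the Mermin–Wagner argument.

## Table of contents

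1. Introduction and main results
2. Coming down from infinity
3. Mass gap for the conditioned field
4. Affine deformations of the vacuum
5. Entropy cost of a translation
6. Proof of translation invariance

Appendix A. Large-mass estimates

## 1 Introduction and main results

Fix a coupling constant $\lambda>0$ and a mass parameter $r\in\mathbb R$. On the lattice $\varepsilon\mathbb Z^3$, $\varepsilon=2^{-n}$, we write $\int$ for $\varepsilon^3$ times the sum over sites, $\phi(f)=\int\phi f$, and $\Delta_\varepsilon$ for the nearest neighbour Laplacian. Let $C_M$ be the kernel of $(M^2-\Delta_\varepsilon)^{-1}$. The counterterm is $r_\varepsilon=r_\varepsilon(1)$, where

$$r_\varepsilon(M):=-3\lambda\,C_M(0)+6\lambda^2\int C_M^3. \tag{1.1}$$

We use the same letter for an open cube and for its set of lattice points, and put $Q_R=(-R,R)^3$. The measure in a cube $Q$ with boundary condition $\eta$ is

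$$\gamma_Q^\eta(\mathrm d\phi)\propto\exp\Big(\phi(h^\eta)-\int_Q\Big[\tfrac12\phi(-\Delta_\varepsilon)\phi+\tfrac\lambda4\phi^4+\tfrac12(r+r_\varepsilon)\phi^2\Big]\Big)\mathrm d\phi. \tag{1.2}$$

Here $\phi$ is extended by zero outside $Q$, and $h^\eta(x)=\varepsilon^{-2}\sum_{y\sim x,\,y\notin Q}\eta(y)$.

We define continuum Gibbs states through their lattice approximations. Put $b=b_\varepsilon:=\exp((\log\varepsilon)^2)$. A probability measure $\mu$ on $\mathscr D'(Q)$ belongs to $\mathcal G(Q)$ if it is the limit, in finite-dimensional distributions and along some sequence $\varepsilon\to0$, of lattice measures $\mu_\varepsilon$ with the following two properties. For every cube $Q'\Subset Q$:

* the conditional law in $Q'$ given the remaining spins is (1.2), for small $\varepsilon$;
* $\mu_\varepsilon(\max_{Q'}|\phi|>b_\varepsilon)\to0$.

A *Gibbs state* is a probability measure on $\mathscr D'(\mathbb R^3)$ whose restriction to every $Q_R$ belongs to $\mathcal G(Q_R)$.

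The second property is very mild. Integration by parts at a site where the second moment is largest gives

$$\gamma_Q^\eta(\phi(x)^2)\leqslant\|\eta\|_\infty^2+C\varepsilon^{-3/2}. \tag{1.3}$$

For translation invariant lattice Gibbs measures with finite moments, the same bound holds without $\eta$. The definition therefore covers periodic boundary conditions, and it covers arbitrary boundary conditions bounded by a power of $\varepsilon^{-1}$. It also allows one to condition on events of non-vanishing probability outside larger and larger cubes.

**Theorem 1.1.** *For every $\lambda>0$ and every $r\in\mathbb R$, every Gibbs state of the $\Phi^4_3$ model is invariant under all translations of $\mathbb R^3$.*

For very negative $r$ the model has at least two phases [FSS76], and interfaces between them have a cost of surface order [CGW22]. Theorem 1.1 says that such an interface escapes from every bounded region in the infinite-volume limit, whatever the boundary condition. In particular, there are no Dobrushin states of any orientation.

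We deduce Theorem 1.1 from an estimate in finite volume. An *observable* is a function $g(\phi)=\mathsf g(\phi(f_1),\dots,\phi(f_n))$ with $\mathsf g\in C_b^2$ and $f_i\in C_c^\infty(\mathbb R^3)$. Set $\tau_vg(\phi)=g(\phi(\cdot+v))$.

**Theorem 1.2.** *Let $\lambda>0$, $r\in\mathbb R$, and let $g$ be an observable. There is $C_g<\infty$ such that, for all sufficiently large $R$, all $\mu\in\mathcal G(Q_R)$ and all $|v|\leqslant R/2$,*

$$|\mu(\tau_vg)-\mu(g)|\leqslant\frac{C_g\,|v|}{\sqrt{\log\log R}}. \tag{1.4}$$

Both theorems are proved in Section 6. By tightness, the right-hand side of (1.4) also bounds

$$\limsup_{\varepsilon\to0}\ \sup_{\|\eta\|_\infty\leqslant\varepsilon^{-A}}|\gamma^\eta_{Q_R}(\tau_vg-g)|$$

for every $A$.

We do not expect the rate in (1.4) to be optimal. We also do not classify the translation invariant states. On the lattice they are the mixtures of the plus and minus states, by [Bod06] for the Ising model and by [GPPS22] for the $\phi^4$ model.

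**Proof idea.** A Mermin–Wagner argument translates the field in $Q_R$ by $a$ and leaves it unchanged outside $Q_{2R}$. The strain is of order $a/R$ in a volume $R^3$. The entropy cost is therefore $a^2R$, which is too large by a factor $R$. Almost all of this cost comes from the pure phases, which should not resist a shear. We need to remove it without knowing where the interfaces are, and without any information on the decay of correlations in the phases.

We use a deformation that is affine on each of seven cells. We observe only noisy block averages of the field, in walls of thickness $\log R$ between the cells. This conditioning acts as a large mass, so the cells decouple (Proposition 3.2). In one cell, the deformation perturbs the Hamiltonian by a multiple of the energy or of the momentum. Since the momentum is bounded by the energy (Lemma 4.1), the second-order cost is controlled by the entropy relative to the vacuum (Lemma 4.2). This entropy is at most of the order of the volume of the walls.

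The total cost is then $a^2\log R$ (Proposition 5.1). The sum of $1/\log R$ over geometrically growing scales diverges, and a martingale argument concludes the proof.

**Related literature.** All Gibbs states of the planar Ising model are translation invariant [Aiz80; Hig81]. This fails in three dimensions at low temperature [Dob72], and in higher dimensions at all subcritical temperatures [JL26].

Capillary wave theory [BLS65] predicts that interfaces in three-dimensional continuum systems are always rough. Rigorous delocalisation results mostly concern effective height models; see [FS81] and the survey [Vel06]. Tilted interfaces of the three-dimensional Ising model at low temperature are treated in [LL26]. For continuum particle systems, conservation of translation symmetry was proved in two dimensions [FP81; Ric07]. The use of an energy bound of order $R^2$ to reach dimension three comes from the proof of De Giorgi's conjecture in [AC00].

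For $\Phi^4_3$, particular translation invariant states are constructed at all couplings in [GH21]. Uniqueness of the invariant measure of the infinite-volume dynamic is proved at weak coupling in [DHYZ25], and in the whole high-temperature phase in [Erg26]. We know of no earlier result that gives translation invariance for general boundary conditions in the two-phase region.

Several of our tools are borrowed. Conditioning on a noisy copy of the field is stochastic localisation [Eld13], and its combination with the inequality of [DSS23] is due to [BD24]. Gaussian block averages are standard in renormalisation group theory; see [Dim13]. Proposition 2.2 is a static counterpart of the localisation bounds of [MW20]. The part of Lemma 4.2 that concerns a change of time follows the idea behind the thermodynamic uncertainty relation [GHPE16].

**Comparison with [DG26].** Duch and Gubinelli prove a mass gap for the fractional $\Phi^4_2$ model at small coupling, by showing that the linearised dynamic contracts. As they explain, this leads to uniqueness and hence to translation invariance. That route is closed once there are several phases. We instead prove a mass gap for a conditioned measure, uniformly in the conditioning and at every coupling. It too comes from a contracting Langevin dynamic, here for an auxiliary field. Unlike [DG26], we rely on correlation inequalities, so our proof is limited to the scalar model.

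**Notation.** Distances in $\mathbb R^3$ are taken in the maximum norm $|\cdot|$. The Euclidean norm of a finite vector is $\|y\|$, and $\mathrm{Ent}(\nu|\mu)$ is relative entropy. Inequalities between kernels are pointwise. Constants $c,C$ may depend on $\lambda$ and $r$, but not on $\varepsilon$, $R$, the boundary condition or the state. Lattice statements are made for sufficiently small $\varepsilon$.

## 2 Coming down from infinity

### 2.1 Correlation inequalities

For functions $t\geqslant0$ and $h$ on a cube $Q$, let $\langle\cdot\rangle_{t,h}$ be the probability measure proportional to $\exp(\phi(h)-\frac12\int t\phi^2)\gamma_Q^0$. Denote its mean by $m_t(h)$ and its covariance kernel by $G_{t,h}$. A boundary condition is the special case $h=h^\eta$.

We use the FKG, Griffiths and GHS inequalities [SG73]. By FKG, the measure is positively associated and stochastically increasing in $h$. By Griffiths, $G_{t,0}$ and $m_t(k)$, for $k\geqslant0$, increase with $Q$ and decrease with $t$. By GHS, $G_{t,k}$ decreases with $k\geqslant0$. Hence, for $k,k'\geqslant0$,

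$$m_t(k+k')\leqslant m_t(k)+m_t(k'),\qquad m_t(k+k')\leqslant m_t(k)+G_{t,k}k',\qquad G_{t,k}k\leqslant m_t(k). \tag{2.1}$$

In particular, for a random field $k'\geqslant0$,

$$\mathbb Ek'\leqslant k\quad\Longrightarrow\quad\mathbb E\,m_t(k')\leqslant2m_t(k). \tag{2.2}$$

The Ding–Song–Sun inequality [DSS23, Theorem 1.1 and Remark 1.5] states that, for arbitrary $h$ and for $k\geqslant0$,

$$0\leqslant m_t(h+k)-m_t(h-k)\leqslant2m_t(k),\qquad0\leqslant G_{t,h}\leqslant G_{t,0}. \tag{2.3}$$

To *observe with strength* $s\geqslant0$ means to condition on $\mathsf Y=s\phi+\sqrt s\,\xi$, where $\xi$ is an independent lattice white noise. This turns $\langle\cdot\rangle_{t,h}$ into $\langle\cdot\rangle_{t+s,h+\mathsf Y}$. In this way we can raise the mass to a constant $T\in[T_0,\varepsilon^{-1}]$, for which Lemma A.1 provides convolution kernels $G_T$ and $K_T$.

**Lemma 2.1.** *If $T\in[T_0,\varepsilon^{-1}]$ and $0\leqslant t\leqslant T$, then $G_{t,h}\leqslant G_T+G_T\,(T-t)\,G_{t,h}$.*

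**Proof.** Observe with strength $s=T-t$. Then

$$G_{t,h}(x,z)=\mathbb E\,G_{T,h+\mathsf Y}(x,z)+\mathrm{Cov}\big(m_T(h+\mathsf Y)(x),\phi(z)\big).$$

By (2.3), $G_{T,h+\mathsf Y}\leqslant G_T$. For the same reason, $(G_T*(s\phi))(x)-m_T(h+s\phi+\sqrt s\xi)(x)$ is increasing in $\phi$ for fixed $\xi$. Apply FKG to the last term. □

### 2.2 Influence of the boundary condition

Let $U(T,d):=m_T(h^b)(0)$, computed in $Q_d$ with the constant boundary condition $b$.

**Proposition 2.2.** *If $x+Q_d\subset Q$ and $t\geqslant T$ on $x+Q_d$, then, in $Q$,*

$$m_t(h^b)(x)\leqslant2U(T,d). \tag{2.4}$$

*Moreover, after enlarging $T_0$,*

$$\limsup_{\varepsilon\to0}U(0,d)<\infty\quad(d>0),\qquad U(T_0,d)\leqslant e^{-d}\quad(d\geqslant1). \tag{2.5}$$

**Proof.** *Step 1.* Put $u=m_t(h^b)$, extended by $b$ outside $Q$. Integration by parts gives

$$-\Delta_\varepsilon u+\lambda\langle\phi^3\rangle+(r+r_\varepsilon+t)u=0,$$

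and Griffiths' inequality gives $\langle\phi^3\rangle\geqslant u^3$. Since $|r_\varepsilon|\leqslant C/\varepsilon$, the maximum principle yields $u\leqslant b$.

Couple the fields with boundary conditions $\pm b$ so that $\phi^+\geqslant\phi^-$. Then $\psi=(\phi^+-\phi^-)/2$ is nonnegative and has mean $u$. Condition each field on its values outside $x+Q_d$, and observe it inside with constant strength $s$, using the same noise for both. By (2.3), (2.1) and (2.2),

$$u(x)\leqslant\mathbb E\,m_{t+s}(h^\psi+s\psi)(x)\leqslant2m_{t+s}(h^b)(x)+\mathbb E\,m_{t+s}(s\psi)(x), \tag{2.6}$$

where the means $m_{t+s}$ are computed in $x+Q_d$. Taking $s=0$ proves (2.4).

*Step 2.* Take $Q=Q_{3d}$, $t=T$ and $s=T'-T$. Then $u\leqslant B':=2U(0,d)$ on $Q_{2d}$. By (2.6) and Lemma A.1,

$$u\leqslant B+K*(u1_{Q_{2d}})\quad\text{on }Q_d,\qquad K\leqslant T'G_{T'},\qquad\int K\leqslant1-\omega,$$

in each of the following two cases:

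* $T\geqslant T_0$, $T'=3^8T$, $B=2U(T',d)$, $K=(T'-T)G_{T'}$ and $\omega=3^{-9}$;
* $T=0$, $T'\geqslant T_0$, $B=2U(T',d)+CT'^{3/8}$, $K=K_{T'}$ and $\omega=cT'^{-1/4}$.

Let $\theta=c\sqrt{\omega T'}$ with $c$ small. By (A.1), $\int K(x)\cosh(\theta x_j)\leqslant1$. Hence the function

$$B/\omega+2B'e^{-\theta d}\sum_{j=1}^3\cosh(\theta x_j)$$

is a supersolution, and it dominates $u$ on $Q_{2d}\setminus Q_d$. It therefore dominates $u$ on $Q_d$. Evaluating at the origin and renaming the masses, we obtain

$$U(T,3d)\leqslant C\,U(3^8T,d)+Ce^{-c\sqrt Td}\,U(0,d), \tag{2.7}$$

$$U(0,3d)\leqslant CT^{1/4}\big(U(T,d)+T^{3/8}\big)+Ce^{-cT^{3/8}d}\,U(0,d), \tag{2.8}$$

as long as the nonzero masses lie in $[T_0,\varepsilon^{-1}]$.

*Step 3.* Let $J$ be maximal with $3^{8J}\leqslant\varepsilon^{-1}$. We prove by downward induction on $j\in[j_0,J]$ that

$$U(0,3^{-j})\leqslant e^{3^j},\qquad U(3^{8j},3^{-j}D)\leqslant e^{-3^jD}\quad\text{for all }D\geqslant1. \tag{2.9}$$

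For $j=J$ the left-hand sides are at most $b$ and $C\varepsilon^{-2}b\,e^{-c27^JD}$, the latter by (2.1) and (A.1). This suffices because $3^J\geqslant c\,\varepsilon^{-1/8}$.

Assume (2.9) for $j+1$. Then (2.8), (2.7) and (2.4) bound the left-hand sides at level $j$ by

$$C3^{5j}+Ce^{-c9^j+3^{j+1}}\qquad\text{and}\qquad Ce^{-3^{j+1}D}+Ce^{-c27^jD+3^{j+1}}.$$

This gives (2.9) for $j\geqslant j_0$, with $j_0$ independent of $\varepsilon$. Replacing $T_0$ by $3^{8j_0}$ proves (2.5). □

### 2.3 A priori bounds

**Proposition 2.3.** *Let $|\eta|\leqslant b$ and $|k|\leqslant\bar k$, where $k$ is supported at distance at least $d>0$ from $\partial Q$. Then*

$$\log\gamma_Q^\eta(e^{\phi(k)})\leqslant C_d\|k\|_1+C\|\bar k\|_{H^{-1}}^2. \tag{2.10}$$

**Proof.** Let $u=m_0(\bar k)$. Couple the measures with fields $\pm\bar k$ monotonically, and observe with strength $T_0$ in all of $Q$. As in (2.6), we get

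$$u\leqslant G_{T_0}*\bar k+C+K_{T_0}*u.$$

Hence $u\leqslant C+\Gamma*\bar k$, where $\Gamma=\sum_{n\geqslant0}K_{T_0}^{*n}*G_{T_0}$ satisfies $|\hat\Gamma(p)|\leqslant C(1+|p|^2)^{-1}$. For $s\in[0,1]$, Proposition 2.2 now gives

$$|m_0(h^\eta+sk)|\leqslant m_0(h^b)+m_0(\bar k)\leqslant C_d+\Gamma*\bar k$$

on the support of $k$. Pair with $k$ and integrate over $s$. □

Let $\mu\in\mathcal G(Q)$. We may condition its approximations on the event that $|\phi|\leqslant b$ on the boundary of a given smaller cube, without changing the limit. Thus (2.10) holds for $\mu$. It also gives tightness and uniform integrability of the approximations, and their equicontinuity under translations. In particular, a translate of $\mu$ belongs to the class $\mathcal G$ of the translated cube.

Suppose that $f_1,\dots,f_N\geqslant0$ satisfy $\|f_i\|_1\leqslant C$ and $\|\sum z_if_i\|_{H^{-1}}\leqslant C\|z\|$, and let $X_i=\phi(f_i)$. Gaussian linearisation in (2.10), followed by the entropy inequality, gives

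$$\mu(e^{c\|X\|^2})\leqslant e^{CN},\qquad\nu(\|X\|^2)\leqslant C\big(N+\mathrm{Ent}(\nu|\mu)\big) \tag{2.11}$$

for every probability measure $\nu$. The same holds for the lattice approximations.

## 3 Mass gap for the conditioned field

### 3.1 Block observations

Put $T_*=4T_0$. A small constant $\delta>0$ will be fixed in Lemma 3.1. A *bump* is a smooth probability density on $\mathbb R^3$ that is bounded by $2\delta^{-3}$ and has support of diameter at most $3\delta$. For a finite family $A=(\rho_i)$ of bumps, set

$$t_A=T_*\delta^3\sum_{i\in A}\rho_i,\qquad X_i=\sqrt{T_*\delta^3}\,\phi(\rho_i),\qquad Y_i=X_i+\xi_i,$$

where the $\xi_i$ are independent standard Gaussians. All our families satisfy $t_A\leqslant5T_*$. The log-density of $Y_A$ is

$$\mathcal L^\mu(A,y):=\log\mu\Big(\prod_{i\in A}(2\pi)^{-1/2}e^{-(y_i-X_i)^2/2}\Big).$$

The entropy of $\mu(\cdot\,|\,Y_A=y)$ relative to $\mu$ is at most $-\mathcal L^\mu(A,y)$. Jensen's inequality and (2.11) therefore give, for $A\subset B$,

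$$-C|A|-\|y\|^2\leqslant\mathcal L^\mu(A,y)\leqslant0,\qquad\mu(\|Y_B\|^2\,|\,Y_A=y)\leqslant C(|B|+\|y\|^2). \tag{3.1}$$

A family $B$ *fills* a cube $Q$ if its supports lie in $Q$ at distance at least $\delta$ from $\partial Q$, and $t_B\geqslant T_*/2$ at all points of $Q$ at distance at least $10\delta$ from $\partial Q$. For such a family define the lattice measure

$$\nu_h\propto\exp\Big(\phi(h)-\frac12\sum_{i\in B}X_i^2\Big)\gamma_Q^0.$$

We write $\nu_{B,y}$ when $\phi(h)=\sum y_iX_i$. We say that $F\geqslant0$ *dominates* $g$ if both $\phi(F)+g$ and $\phi(F)-g$ are increasing. Observables and the variables $X_i$ are dominated by bounded functions of compact support.

**Lemma 3.1.** *There are $\delta,\kappa>0$ such that the following holds. Let $B$ fill $Q$, let $x_0\in Q$ and put $w=e^{-\kappa|\cdot-x_0|}$. Let $F$ dominate $g$ and be supported at distance at least $\delta$ from $\partial Q$. Then, for all $h,k$ and all $|\eta|\leqslant b$,*

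$$|\nu_{h+k}(g)-\nu_h(g)|\leqslant C\|w^{-1}F\|_2\|wk\|_2, \tag{3.2}$$

$$|\nu_{h+h^\eta}(g)-\nu_h(g)|\leqslant C\|w^{-1}F\|_2\,e^{-c\,\mathrm{dist}(x_0,\partial Q)}. \tag{3.3}$$

*The bound (3.2) also holds with $w=1$.*

**Proof.** Let $n_i=\int\rho_i$ be the lattice integral, which tends to one. Put

$$t=T_*\delta^3\sum_in_i\rho_i,\qquad(D\phi)_i(x,x')=\big(\tfrac12T_*\delta^3\rho_i(x)\rho_i(x')\big)^{1/2}(\phi(x)-\phi(x')).$$

Then $\sum X_i^2=\int t\phi^2-\|D\phi\|^2$. Also $t\leqslant6T_*$, and $t\geqslant T_0$ outside the boundary layer $\mathcal N$ of width $10\delta$. The constants in Steps 1 and 2 do not depend on $\delta$.

*Step 1: decay.* Let $\tilde G$ be the covariance at zero field and mass $T_01_{\mathcal N^c}$. Then $G_{t,h}\leqslant\tilde G$ for all $h$, and Lemma 2.1 gives

$$\tilde G\leqslant G_{T_0}+T_0G_{T_0}1_{\mathcal N}\tilde G.$$

Use the norm $\|G\|_*=\sup_x\int G(x,z)e^{|x-z|}\mathrm dz$. The exponential moment and the $L^2$ bound in Lemma A.1 show that $\|T_0G_{T_0}1_{\mathcal N}\|_*\leqslant1/2$ for small $\delta$. Hence $\|\tilde G\|_*\leqslant C$.

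*Step 2: regularity.* Let $f\geqslant0$ and $u=G_{t,h}f$, extended by zero. Then $u\geqslant0$ and $\|u\|_2\leqslant C\|f\|_2$. For $T\geqslant6T_*$, Lemma 2.1 gives $u\leqslant G_T*(f+Tu)$. Pairing with $u$ yields

$$\int(1-T\hat G_T(p))\,|\hat u(p)|^2\,\mathrm dp\leqslant CT^{-1}\|f\|_2^2.$$

By Lemma A.1, the factor $1-T\hat G_T$ is at least $-CT^{-1/2}$ everywhere, and at least $1/2$ for $|p|\geqslant C\sqrt T$. So the part of $u$ with frequencies above $C\sqrt T$ has norm at most $CT^{-1/4}\|f\|_2$.

For any function $u'$ we have $\|Du'\|\leqslant C\min(\|u'\|_2,\delta\|\nabla_\varepsilon u'\|_2)$. It follows that

$$\|Du\|\leqslant C(\delta\sqrt T+T^{-1/4})\|f\|_2.$$

A general $f$ is split into its positive and negative parts. Choose $T$ large and then $\delta$ small, so that $\|DG_{t,h}D^*\|\leqslant1/4$ for all $h$.

Let $w$ act on the $i$-th component by its value at a fixed point of $\operatorname{supp}\rho_i$. By Step 1 and Schur's test, conjugation by $w$ changes $DG_{t,h}D^*$ by $O(\kappa)$ in norm. For small $\kappa$ we get

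$$\sup_h\|w\,DG_{t,h}D^*w^{-1}\|\leqslant1/2. \tag{3.4}$$

*Step 3: contraction.* Gaussian linearisation of $e^{\|D\phi\|^2/2}$ gives

$$\nu_h=\int\langle\cdot\rangle_{t,h+D^*\zeta}\,P_h(\mathrm d\zeta),$$

where $P_h$ is the invariant law of the finite-dimensional diffusion

$$\mathrm d\zeta=\big(-\zeta+D\,m_t(h+D^*\zeta)\big)\mathrm d\tau+\sqrt2\,\mathrm dW.$$

Run the stationary diffusions for $h$ and for $h+k$ with the same noise. Let $v$ be the restriction of $m_t(|k|)$ to the points at distance at least $\delta$ from $\partial Q$. By (3.4) and (2.3),

$$\partial_\tau\|w(\zeta-\zeta')\|\leqslant-\tfrac12\|w(\zeta-\zeta')\|+C\|wv\|_2.$$

Letting $\tau\to\infty$, we obtain a coupling of $P_h$ and $P_{h+k}$ with $\|w(\zeta-\zeta')\|\leqslant C\|wv\|_2$.

By FKG and (2.3), we have $|\langle g\rangle_{t,h}-\langle g\rangle_{t,h'}|\leqslant C\int F\,m_t(|h-h'|)$. Combining this with (2.1) and Step 1 gives

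$$|\nu_{h+k}(g)-\nu_h(g)|\leqslant C\|w^{-1}F\|_2\|wv\|_2.$$

The bound $v\leqslant\tilde G|k|$ proves (3.2). For $k=h^\eta$, Proposition 2.2 gives $v(x)\leqslant Ce^{-\mathrm{dist}(x,\partial Q)}$, which proves (3.3). □

### 3.2 Screening

From now on $\delta$ is fixed, $R$ is large, and $\ell=C_0\log R$ with a sufficiently large constant $C_0$. Measures that are compared with each other are always limits along the same sequence of lattice spacings.

We say that $(A,y)$ and $(A',y')$ *agree on* a set $\mathcal V$ if the bumps meeting $\mathcal V$ are the same in both families, these bumps carry the same data, and $t_A\geqslant T_*/2$ on $\mathcal V$.

**Proposition 3.2.** *Let $\mu,\mu'\in\mathcal G(Q_{10R})$. Let $A,A'$ be supported in $Q_{5R}$, with $t_A,t_{A'}\leqslant2T_*$. Put $N=1+\|y\|+\|y'\|$.*

*(a) If $(A,y)$ and $(A',y')$ agree on $x_0+Q_{\ell/2}$, and $g$ is dominated by a function $F$ supported in $Q_{5R}$, then*

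$$|\mu(g\,|\,Y_A=y)-\mu'(g\,|\,Y_{A'}=y')|\leqslant R^{-40}N\,\|w^{-1}F\|_2.$$

*(b) Let $S\subset A\cap A'$, and suppose that $(A,y)$ and $(A',y')$ agree on the $\ell/2$-neighbourhood of the supports of $S$. Then*

$$\big|\mathcal L^\mu(A,y)-\mathcal L^\mu(A\setminus S,y)-\mathcal L^{\mu'}(A',y')+\mathcal L^{\mu'}(A'\setminus S,y')\big|\leqslant R^{-30}N^2.$$

*(c) In the setting of (b), let $x_0$ lie in the support of a bump of $S$, and let $g$ be bounded and dominated as in (a). Then*

$$|\mu(g\,|\,Y_{A\setminus S}=y)-\mu'(g\,|\,Y_{A'\setminus S}=y')|\leqslant R^{-15}N\big(\|g\|_\infty+\|w^{-1}F\|_2\big).$$

**Proof.** Let $B\supset A$ fill $Q_{6R}$, and assume that no bump of $B\setminus A$ meets $x_0+Q_{\ell/4}$. Let $\bar y$ be data on $B$ that coincide with $y$ on the bumps meeting this cube.

Condition the lattice approximation of $\mu(\cdot\,|\,Y_A=y)$ on $Y_{B\setminus A}$ and on the boundary values of $Q_{6R}$. We may assume that the latter are bounded by $b$. The result is one of the measures $\nu_h$. Remove the boundary condition by (3.3), replace the data by $\bar y$ using (3.2), and average using (3.1). This gives

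$$\limsup_{\varepsilon\to0}|\mu(g\,|\,Y_A=y)-\nu_{B,\bar y}(g)|\leqslant Ce^{-c\ell}\big(R^{3/2}+\|y\|+\|\bar y\|\big)\|w^{-1}F\|_2. \tag{3.5}$$

For (a), put $\mathcal V=x_0+Q_{\ell/2}$. Let $B$ consist of three parts: the family $A$, the bumps of $A'$ that miss $\mathcal V$, and those standard bumps (3.6) in $Q_{6R-\delta}$ that are not contained in $\mathcal V$. Let $\bar y=y$ on the bumps meeting $\mathcal V$, and $\bar y=0$ elsewhere. Then (3.5) applies to both measures with the same $\nu_{B,\bar y}$, and (a) follows if $C_0$ is large.

For (b), let $q$ and $q'$ be the conditional densities of $Y_S$ given the remaining data in the two systems. The derivative $\partial_i\log(q/q')$ is the difference of the two conditional means of $X_i$. Since $|S|\leqslant CR^3$, part (a) gives a constant $c_0$ such that

$$|\log(q/q')(z)-c_0|\leqslant CR^{-38}(N^2+\|z\|^2).$$

By (3.1), $\int(q+q')\|z\|^2\leqslant CR^3N^2$. Both $\mathrm{Ent}(q|q')$ and $\mathrm{Ent}(q'|q)$ are nonnegative, so $|c_0|\leqslant CR^{-35}N^2$. This proves (b).

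It also shows that $\mathrm{Ent}(q|q')\leqslant CR^{-35}N^2$. Part (c) follows by integrating (a) over the data on $S$ and using Pinsker's inequality. □

### 3.3 Deformations inside the observed region

Fix $0\leqslant\varrho\in C_c^\infty((-1,1))$ with $\sum_{n\in\mathbb Z}\varrho(\cdot-n)=1$. The *standard bumps* are

$$\rho_i(x)=\delta^{-3}\prod_{k=1}^3\varrho\big((x_k-i_k)/\delta\big),\qquad i\in\delta\mathbb Z^3. \tag{3.6}$$

Fix a coordinate vector $\mathrm e$. Let $\chi$ be smooth and $1/R$-Lipschitz, with $|\chi(0)|\leqslant2$ and $|\nabla^2\chi|+|\nabla^3\chi|\leqslant C/R$. Put

$$\Theta_s(x)=x+s\chi(x)\mathrm e,\qquad|s|\leqslant R/20.$$

The images of the standard bumps under $\Theta_s$ are again bumps. For the full deformed grid, the function $t_A$ takes values in $[T_*/2,2T_*]$.

For an index set $I\subset\delta\mathbb Z^3\cap Q_{3R}$, we denote the corresponding objects by $X_i^s$, $Y_I^s$ and $\mathcal L_s^\mu(I,y)$. Data are extended by zero when necessary. Set

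$$a=1/R,\qquad\mathsf D^2f(s)=f(s+a)+f(s-a)-2f(s),$$

where it is understood that $|s\pm a|\leqslant R/20$.

**Lemma 3.3.** *Let $\mu$ be a translation invariant Gibbs state. Suppose that $y$ is supported in $S$, and that $I$ contains all indices within distance $\ell$ of $S$. Then*

$$\big|\mathsf D^2\big[\mathcal L^\mu_s(I,y)-\mathcal L^\mu_s(I,0)\big]\big|\leqslant CR^{-4}\sum_{i\in S}(1+|y_i|^3).$$

**Proof.** The bracket equals

$$-\tfrac12\|y\|^2+\sum_iy_i\int_0^1\mu(X_i^s\,|\,Y_I^s=\theta y)\,\mathrm d\theta.$$

It therefore suffices to show that, for $i\in S$,

$$|\mathsf D^2\mu(X_i^s\,|\,Y_I^s=y)|\leqslant CR^{-4}\bar y_i^2+CR^{-40}(1+\|y\|),\qquad\bar y_i^2:=1+\sum_je^{-c|i-j|}y_j^2. \tag{3.7}$$

By translation invariance, for $|\sigma|\leqslant a$ we may replace $\Theta_{s+\sigma}$ by $\Theta_s+\sigma(\chi-\chi(i))\mathrm e$. Let $B$ consist of all indices whose bumps at $\sigma=0$ lie in $Q_{6R-2\delta}$. The deformed family fills $Q_{6R}$ for all $|\sigma|\leqslant a$. By (3.5), we may replace the conditional measure by $\nu=\nu_{B,y}$, at the price of the last term in (3.7).

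Write $X_j=\phi(f_j)$, and let a dot denote the derivative in $\sigma$. Because $\chi(i)$ has been subtracted,

$$\|\dot f_j\|_2\leqslant CR^{-1}(1+|i-j|),\qquad\|\ddot f_j\|_2\leqslant CR^{-2}(1+|i-j|)^2. \tag{3.8}$$

Put $V_j=-\frac12(y_j-X_j)^2$ and denote cumulants by semicolons. Then

$$\partial_\sigma^2\nu(X_i)=\nu(\ddot X_i)+2\sum_j\nu(\dot X_i;\dot V_j)+\sum_j\nu(X_i;\ddot V_j)+\sum_{j,k}\nu(X_i;\dot V_j;\dot V_k). \tag{3.9}$$

We next bound cumulants of linear variables. Consider test functions of unit $L^2$ norm, each supported in a unit cube. By (3.2), their covariances under $\nu_h$ decay exponentially, uniformly in $h$. Since the variance bound holds for all $h$, the centred variables are uniformly sub-Gaussian. Hence their cumulants of any fixed order $n\geqslant2$ are uniformly bounded.

A cumulant of order $n$ is a derivative of order $n-2$, in $h$, of the covariance of its two most distant arguments. Apply the Landau–Kolmogorov inequality

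$$\|\nabla^m\psi\|_\infty^2\leqslant C\|\psi\|_\infty\|\nabla^{2m}\psi\|_\infty$$

with $m=n-2$. It shows that the cumulant decays exponentially in the diameter of the union of the supports. Finally, $\nu_0$ is even, so by (3.2) the mean of such a variable located near the $j$-th bump is at most $C\bar y_j$.

Each $\dot V_j$ and $\ddot V_j$ is a sum of products of two affine functions of $\phi$. Expand (3.9) into cumulants of these factors. Only partitions that connect $i$, $j$ and $k$ occur, and each product contributes at most one singleton. With (3.8), this gives $|\partial_\sigma^2\nu(X_i)|\leqslant CR^{-2}\bar y_i^2$, after decreasing $c$. This proves (3.7). □

## 4 Affine deformations of the vacuum

### 4.1 The spectral condition on the lattice

Let $\mu_\varepsilon^+$ be the maximal tempered Gibbs measure on $\varepsilon\mathbb Z^3$. It has finite moments and is invariant under the lattice symmetries. It also has the global Markov property: given the spins on the boundary of any set, finite or infinite, the spins inside and outside are independent [BH82]. As a limit of periodic states in a vanishing uniform field, it obeys the infrared bound [FSS76]

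$$\mu_\varepsilon^+(\phi(f)^2)\leqslant\int f\,(-\Delta_\varepsilon)^{-1}f\qquad\text{if }\int f=0. \tag{4.1}$$

By (1.3) and Proposition 2.3, we may pass to a subsequence along which $\mu_\varepsilon^+$ converges to a Gibbs state $\mu^+$. This state is invariant under dyadic translations, and hence under all translations.

By (4.1), fields smeared over a coordinate plane are approximated in $L^2$ by their mollifications, uniformly in $\varepsilon$. They are therefore well defined under $\mu^+$ and continuous in $L^2$ under translations, and their lattice versions converge jointly in law.

Let $\pi$ be the law under $\mu_\varepsilon^+$ of the field on the plane $x_1=0$, and set $\vartheta=2\varepsilon$. On $L^2(\pi)$, let $P$ be the Markov transfer operator over a distance $\vartheta$ in the first direction. Let $V$ be the translation by $\vartheta$ in the second direction.

**Lemma 4.1.** *The operators $P$ and $V$ commute, $0\leqslant P\leqslant1$, and $|1-V|\leqslant4(1-P)$.*

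**Proof.** We work in lattice units. The one-step transfer operator is self-adjoint by reflection invariance, and it commutes with the unit translation. Let $\varsigma(\mathrm dt,\mathrm dp)$ be their joint spectral measure in a bounded local function $F$, and put $z=te^{\mathrm ip}$. Then

$$\int t^nz^j\bar z^k\,\mathrm d\varsigma=\mu_\varepsilon^+\big(\bar F\,\tau_{(n+j+k,\,j-k,\,0)}F\big),\qquad n,j,k\geqslant0.$$

Fix a large even $n$. The plane $x_1+x_2=n/2$ then separates the two factors on the right, for all $j,k$. By the Markov property for the planes parallel to it, the right-hand side has the form $\langle F',\mathsf T^j\mathsf U^kF''\rangle$. Here $\mathsf U$ is the unitary translation by $(1,-1,0)$, and $\mathsf T$ is the transfer operator for the step $(1,1,0)$.

Reflection in the diagonal plane shows that the transfer operators for the steps $(1,0,0)$ and $(0,1,0)$ are adjoint to each other. Hence $0\leqslant\mathsf T\leqslant1$. For every real polynomial $q$ we obtain

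$$\int t^n|q(z)|^2\,\mathrm d\varsigma\leqslant\|F\|^2\sup_{[0,1]}|q|\ \sup_{|\zeta|=1}|q(\zeta)|.$$

This extends to real rational functions without poles in the closed unit disc. Applying it to high powers of $q$ shows that $|q(z)|^2$ is at most the product of the two suprema, at every point of $\operatorname{supp}\varsigma$ with $t\neq0$.

Take $q=u/(u+\alpha)^2$, where $u=(1-z)/(1+z)$ and $\alpha>0$. The two suprema are at most $1/(4\alpha)$ and $1/(2\alpha)$. If $z\neq\pm1$, the choice $\alpha=|u|$ gives $\operatorname{Re}u\geqslant(\sqrt2-1)|u|$. Equivalently,

$$|1-z^2|\leqslant(\sqrt2+1)(1-t^2).$$

Therefore $|1-e^{2\mathrm ip}|\leqslant4(1-t^2)$. This inequality is trivial when $t=0$ or $z=\pm1$. Since local functions are dense, the lemma follows. □

### 4.2 Semiconvexity of the partition function

Let $\tau_1<\dots<\tau_N$. Let $w_k$ be a positive, bounded, Lipschitz function of finitely many smeared fields on the plane $x_1=\tau_k$, and put $\mathsf w=\prod_kw_k$. For $\mathrm e\in\{\mathrm e_1,\mathrm e_2\}$ define

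$$A_sx=x+sx_1\mathrm e,\qquad Z(s)=\mu^+\big(\mathsf w(\phi\circ A_s)\big),\qquad\nu=\mathsf w\,\mu^+/Z(0).$$

**Lemma 4.2.** *There is an absolute constant $C$ such that, for $|s|\leqslant1/4$,*

$$Z(s)Z(-s)\geqslant Z(0)^2\exp\big(-Cs^2\,\mathrm{Ent}(\nu|\mu^+)\big). \tag{4.2}$$

**Proof.** By approximation we may assume that the $w_k$ are bounded away from zero. Put $L=(P-1)/\vartheta$, and define the bounded Markov generators

$$L_s=(1+s)L\quad\text{if }\mathrm e=\mathrm e_1,\qquad L_s=L+|s|(V^{\operatorname{sgn}s}-1)/\vartheta\quad\text{if }\mathrm e=\mathrm e_2.$$

Let $\psi^s$ equal $1$ before time $\tau_1$, solve $\partial_\tau\psi^s=L_s\psi^s$, and be multiplied by $w_k$ at time $\tau_k$. Let $Z_\varepsilon(s)$ be the value of $\pi(\psi^s)$ after time $\tau_N$. This is the expectation under $\mu_\varepsilon^+$ of the product of the $w_k$, placed at positions with Poisson increments. These positions concentrate as $\varepsilon\to0$. Hence

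$$Z_\varepsilon(0)\to Z(0),\qquad Z_\varepsilon(s)Z_\varepsilon(-s)\to Z(s)Z(-s).$$

Write $\psi=\psi^0$. Let $\hat\psi$ be the analogous backward solution, equal to $1/Z_\varepsilon(0)$ after $\tau_N$. Then $p=\psi\hat\psi$ is a probability density that is continuous in $\tau$. All these functions are bounded above and away from zero, uniformly in $\varepsilon$.

Let $j$ be $\vartheta^{-1}$ times the joint law of the fields on two planes at distance $\vartheta$. This measure is symmetric. A prime denotes evaluation on the second plane. Put

$$\alpha=\hat\psi\,\psi',\qquad\beta=\hat\psi'\,\psi,\qquad\varphi(z)=e^z-1-z.$$

Exchanging the planes exchanges $\alpha$ and $\beta$, and $\alpha\beta=pp'$.

Let $F=\log(\psi^s/\psi)$ and $z=F'-F$. The function $F$ is continuous in $\tau$. Between the times $\tau_k$ we have

$$\pi(F\,\partial_\tau p)=-\int\alpha z\,\mathrm dj,\qquad\pi\Big(p\,\frac{L\psi^s}{\psi^s}\Big)=\int(\alpha e^z-p)\,\mathrm dj.$$

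It follows that

$$\partial_\tau\pi(pF)=\int\alpha\varphi(z)\,\mathrm dj+\pi\Big(p\,\frac{(L_s-L)\psi^s}{\psi^s}\Big)=:\mathcal R_s. \tag{4.3}$$

Jensen's inequality at the final time gives

$$\log\frac{Z_\varepsilon(s)}{Z_\varepsilon(0)}\geqslant\int_{\tau_1}^{\tau_N}\mathcal R_s\,\mathrm d\tau. \tag{4.4}$$

*Step 1: entropy.* Repeat the computation (4.3) with $\psi^s$ replaced by the constant $1$. Then $e^z=p/\alpha$, and $\pi(pF)$ jumps by $-\pi(p\log w_k)$ at time $\tau_k$. Since $\varphi(z)\geqslant(e^{z/2}-1)^2$, we obtain

$$\iint(\sqrt\alpha-\sqrt p)^2\,\mathrm dj\,\mathrm d\tau\leqslant H_\varepsilon:=\sum_k\pi(p_{\tau_k}\log w_k)-\log Z_\varepsilon(0).$$

By time reversal, the same bound holds with $\beta$ in place of $\alpha$. The symmetry of $j$ and the triangle inequality then give

$$\iint\big[(\sqrt\alpha-\sqrt\beta)^2+(\sqrt p-\sqrt{p'})^2\big]\mathrm dj\,\mathrm d\tau\leqslant8H_\varepsilon. \tag{4.5}$$

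Moreover, $H_\varepsilon\to\mathrm{Ent}(\nu|\mu^+)$.

*Step 2: the case $\mathrm e=\mathrm e_1$.* Symmetrising (4.3), we find

$$\mathcal R_s=\frac12\int\Big[(1+s)\big(\alpha\varphi(z)+\beta\varphi(-z)\big)+s(\alpha-\beta)z\Big]\mathrm dj+s\int(\alpha-p)\,\mathrm dj.$$

The last term cancels in $\mathcal R_s+\mathcal R_{-s}$. Since $\varphi(z)+qz\geqslant-q^2$ for $q<1$, the square bracket is at least

$$-\frac{s^2(\alpha-\beta)^2}{(1+s)\max(\alpha,\beta)}\geqslant-6s^2(\sqrt\alpha-\sqrt\beta)^2.$$

Now (4.4) and (4.5) give (4.2).

*Step 3: the case $\mathrm e=\mathrm e_2$.* Call a term *negligible* if it is bounded by a constant independent of $\varepsilon$ times

$$\vartheta^{-1}\sum_f\|(V-1)f\|_{L^2(\pi)}^2,\qquad f\in\{\psi,\psi^s,\psi^{-s},\hat\psi\}.$$

We claim that the time integral of such a term tends to zero. Indeed, by Lemma 4.1 and the spectral theorem,

$$\vartheta^{-1}\int_0^\infty\|(V-1)e^{\tau L_s}f\|^2\,\mathrm d\tau\leqslant8\,[f]^2,\qquad[f]^2:=\langle f,(1-P)f\rangle.$$

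The seminorm $[\,\cdot\,]$ does not increase under the semigroups. It satisfies $[fw]\leqslant\|w\|_\infty[f]+\|f\|_\infty[w]$, and $[w_k]\to0$ by (4.1). The claim follows by induction on $k$.

Write $V^\pm=V^{\operatorname{sgn}s}$. Since $e^x-1\geqslant x$, the last term of (4.3) is at least

$$\frac{|s|}\vartheta\,\pi\big(p(V^\pm-1)F\big)+\frac{|s|}\vartheta\,\pi\big(p(V^\pm-1)\log\psi\big). \tag{4.10}$$

The second terms for $s$ and for $-s$ add up to $-|s|\vartheta^{-1}\pi\big((V-1)p\cdot(V-1)\log\psi\big)$, which is negligible.

For the first term, put $\sigma=4|s|$ and $\Psi=\sqrt p\,e^{\mathrm iF/\sigma}$. Then

$$\operatorname{Im}\pi(\bar\Psi\,V^\pm\Psi)=\pi\Big(\sqrt{p\,V^\pm p}\,\sin\frac{(V^\pm-1)F}\sigma\Big).$$

Up to a negligible term, the first term of (4.10) therefore equals $|s|\sigma\vartheta^{-1}\operatorname{Im}\pi(\bar\Psi\,V^\pm\Psi)$. By Lemma 4.1, the absolute value of this expression is at most

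$$2|s|\sigma\int|\Psi-\Psi'|^2\,\mathrm dj\leqslant8s^2\int(\sqrt p-\sqrt{p'})^2\,\mathrm dj+\frac12\int\sqrt{\alpha\beta}\,z^2\,\mathrm dj.$$

Cauchy–Schwarz in Taylor's formula gives $\varphi(z)\varphi(-z)\geqslant z^4/4$. After symmetrisation, this yields

$$\int\alpha\varphi(z)\,\mathrm dj\geqslant\frac12\int\sqrt{\alpha\beta}\,z^2\,\mathrm dj.$$

Hence $\mathcal R_s+\mathcal R_{-s}\geqslant-16s^2\int(\sqrt p-\sqrt{p'})^2\,\mathrm dj$, up to negligible terms. We conclude by (4.4) and (4.5). □

Block observations are not localised on planes. However, they are limits of mixtures of weights that are.

**Proposition 4.3.** *Let the function $\chi$ of Section 3.3 be affine and depend on a single coordinate. Then, for all $I$ and $y$,*

$$\mathsf D^2\mathcal L_s^{\mu^+}(I,y)\geqslant-CR^{-4}(|I|+\|y\|^2).$$

**Proof.** By symmetry, we may assume that $\chi$ depends on $x_1$ and that $\mathrm e\in\{\mathrm e_1,\mathrm e_2\}$. Up to a translation, $\Theta_{s\pm a}=A_{\pm s'}\circ\Theta_s$ with $|s'|\leqslant2R^{-2}$.

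In the first factor of (3.6), approximate $\varrho$ weakly by an average of $M$ point masses. This replaces $X_i^s$ by $\bar X_i=M^{-1}\sum_mX_{im}$, where each $X_{im}$ is a field smeared over a plane orthogonal to $\mathrm e_1$. By (4.1), the approximation converges in $L^2$, both before and after the deformation. So it suffices to prove the bound for $\bar X$, uniformly in $M$. For each $m$, the trace inequality shows that (2.11) applies to $(X_{im})_{i\in I}$.

Let $\nu$ be the measure $\mu^+$ reweighted by $e^{-\|y-\bar X\|^2/2}$. By Jensen's inequality, $\mathrm{Ent}(\nu|\mu^+)\leqslant C|I|+\|y\|^2$. Up to a constant factor,

$$e^{-\|y-\bar X\|^2/2}=\int\prod_{i,m}e^{-(\omega_{im}-X_{im})^2/(2M)}\,\mathrm d\omega,$$

where the integral runs over the affine space $M^{-1}\sum_m\omega_{im}=y_i$. This writes $\nu$ as a mixture of measures $\nu_\omega$ to which Lemma 4.2 applies.

Given $\phi$, the variable $\omega$ is Gaussian on this affine space, with variance $M$ and centred at the projection of $(X_{im})$. The mutual information between $\phi$ and $\omega$ is therefore at most $(2M)^{-1}\sum_{i,m}\nu(X_{im}^2)$. By (2.11),

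$$\mathbb E\,\mathrm{Ent}(\nu_\omega|\mu^+)\leqslant\mathrm{Ent}(\nu|\mu^+)+\frac1{2M}\sum_{i,m}\nu(X_{im}^2)\leqslant C(|I|+\|y\|^2).$$

Finally, write $Z=\int Z_\omega\,\mathrm d\omega$. Cauchy–Schwarz, (4.2) and Jensen's inequality give

$$\sqrt{Z(s')Z(-s')}\geqslant\int\sqrt{Z_\omega(s')Z_\omega(-s')}\,\mathrm d\omega\geqslant Z(0)\exp\big(-Cs'^2\,\mathbb E\,\mathrm{Ent}(\nu_\omega|\mu^+)\big).$$

This proves the proposition. □

## 5 Entropy cost of a translation

Divide $Q_{2R}$ into the cube $P_0=Q_R$ and six truncated pyramids $P_1,\dots,P_6$, on each of which $|x|$ is linear. Let $\Sigma$ be the union of their boundaries.

Let $\chi$ be the convolution of $\min(1,(2-|x|/R)_+)$ with an even mollifier supported in $Q_1$. In $P_c$, at distance more than one from $\Sigma$, it coincides with an affine function $\chi_c$ of one coordinate. Define the following subsets of $\delta\mathbb Z^3$:

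$$\mathcal W=\{i:\mathrm{dist}(i,\Sigma)\leqslant3\ell\},\qquad\mathcal C_c=\{i\in P_c\}\setminus\mathcal W,\qquad\mathcal S_c=\{i\in\mathcal W:\mathrm{dist}(i,\mathcal C_c)\leqslant\ell\}.$$

These are the walls, the cells, and the parts of the walls that line the cells. Note that

$$|\mathcal W|\leqslant CR^2\log R,\qquad\mathcal O:=\mathcal W\cup\bigcup_c\mathcal C_c=\{|i|\leqslant2R+3\ell\}.$$

Let $p_s$ be the law of $Y^s_{\mathcal W}$ under $\mu$, for the deformation defined by $\chi$.

**Proposition 5.1.** *There is $s_R\in[-R/50,R/50]$, depending only on $R$, $\mathrm e$ and $\mu^+$, such that for every $\mu\in\mathcal G(Q_{10R})$,*

$$\mathrm{Ent}(p_{s_R}\,|\,p_{s_R+a})\leqslant Ca^2\log R,\qquad a=1/R.$$

**Proof.** Write $\mathcal L_s^+$ for $\mathcal L_s^{\mu^+}$. Write $\mathcal L_s^c$ for the log-density under $\mu^+$ when $\chi$ is replaced by $\chi_c$. For data $y$ on $\mathcal W$, put $y^c=y1_{\mathcal S_c}$ and $\tilde y=y1_{\{|i|\leqslant2R+2\ell\}}$. We use $\approx$ for equality up to $CR^{-30}(1+\|y\|^2)$, uniformly in $s$.

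The deformations defined by $\chi$ and $\chi_c$ produce the same bumps on $\mathcal C_c\cup\mathcal S_c$. Add the cells to $\mathcal W$ one at a time, with zero data, and apply Proposition 3.2(b) at each step. This gives

$$\mathcal L_s^\mu(\mathcal W,y)\approx\mathcal L_s^\mu(\mathcal O,y)+\sum_c\big[\mathcal L_s^c(\mathcal W,y^c)-\mathcal L_s^c(\mathcal W\cup\mathcal C_c,y^c)\big]. \tag{5.1}$$

Next apply Proposition 3.2(b) with $S=\{|i|\leqslant2R+\ell\}$. The bumps of $\mathcal O\setminus S$ do not depend on $s$. Hence

$$\mathcal L_s^\mu(\mathcal O,y)\approx\mathcal L_s^+(\mathcal O,\tilde y)+c(y), \tag{5.2}$$

with $c(y)$ independent of $s$.

From (5.1), subtract its special case $\mu=\mu^+$, $y=0$, and insert (5.2). We obtain

$$\begin{aligned}\mathcal L_s^\mu(\mathcal W,y)\approx{}&c(y)+E(s)+\sum_c\mathcal L_s^c(\mathcal W,y^c)+\big[\mathcal L_s^+(\mathcal O,\tilde y)-\mathcal L_s^+(\mathcal O,0)\big]\\&-\sum_c\big[\mathcal L_s^c(\mathcal W\cup\mathcal C_c,y^c)-\mathcal L_s^c(\mathcal W\cup\mathcal C_c,0)\big],\end{aligned} \tag{5.3}$$

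where

$$E(s)=\mathcal L_s^+(\mathcal W,0)-\sum_c\mathcal L_s^c(\mathcal W,0).$$

We bound the second difference of each term in (5.3) from below. Proposition 4.3 applies to $\mathcal L_s^c(\mathcal W,y^c)$. Lemma 3.3 applies to all the square brackets, because the $\ell$-neighbourhoods of the supports of $\tilde y$ and $y^c$ lie in $\mathcal O$ and in $\mathcal W\cup\mathcal C_c$, respectively.

It remains to treat $E$, which depends on neither $\mu$ nor $y$. By (3.1), $|E|\leqslant C_1|\mathcal W|$. Let $s_R$ minimise

$$E(s)+10^4C_1|\mathcal W|s^2/R^2$$

over $a\mathbb Z\cap[-R/20,R/20]$. Comparison with $s=0$ gives $|s_R|\leqslant R/50$. The minimum is thus interior, and $\mathsf D^2E(s_R)\geqslant-CR^{-4}|\mathcal W|$. Altogether, at $s=s_R$,

$$\mathsf D^2\mathcal L_s^\mu(\mathcal W,y)\geqslant-CR^{-4}\sum_{i\in\mathcal W}(1+|y_i|^3).$$

Integrate this against $p_{s_R}$. The third moments of the $Y_i$ are bounded by Proposition 2.3, so

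$$\mathrm{Ent}(p_{s_R}|p_{s_R+a})+\mathrm{Ent}(p_{s_R}|p_{s_R-a})\leqslant CR^{-4}|\mathcal W|\leqslant CR^{-2}\log R.$$

Both terms on the left are nonnegative, and the claim follows. □

## 6 Proof of translation invariance

For $\sigma\in\{0,a\}$, let $Y^{R,\sigma}$ be the observation on $\mathcal W$ defined by the map $\Theta_{s_R+\sigma}-s_R\mathrm e$. Write $Y^R=Y^{R,0}$. The corresponding bumps lie in $Q_{3R}\setminus Q_{R/2}$. On $\mathcal C_0\cup\mathcal S_0$, this map is the translation by $\sigma\mathrm e$.

For an observable $g$, let $\partial g$ be the derivative of $\tau_{\sigma\mathrm e}g$ at $\sigma=0$.

**Lemma 6.1.** *For large $R$ and every $\mu\in\mathcal G(Q_{11R})$,*

$$|\mu(\partial g)|\leqslant C_g\sqrt{\log R}\ \mathrm{Var}\big(\mu(g\,|\,Y^R)\big)^{1/2}+C_g\frac{\log R}R. \tag{6.1}$$

**Proof.** Let $q_\sigma$ be the density of $Y^{R,\sigma}$. Proposition 5.1, applied to a translate of $\mu$, gives

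$$\mathsf h^2:=\int(\sqrt{q_a}-\sqrt{q_0})^2\leqslant\mathrm{Ent}(q_0|q_a)\leqslant Ca^2\log R.$$

Let $g_*(y)=\mu^+(g\,|\,Y_{\mathcal S_0}=y)$, defined with the standard bumps. Apply Proposition 3.2(c) with $S=\mathcal C_0$, $A=\mathcal W\cup\mathcal C_0$ and $A'=\mathcal S_0\cup\mathcal C_0$. Since $\mu^+$ is translation invariant, we get

$$|\mu(\tau_{\sigma\mathrm e}g\,|\,Y^{R,\sigma}=y)-g_*(y)|\leqslant C_gR^{-15}(1+\|y\|),\qquad\sigma\in\{0,a\}. \tag{6.2}$$

It follows that

$$\mu(\tau_{a\mathrm e}g)-\mu(g)=\int(g_*-\mu(g))(q_a-q_0)+O(R^{-13}).$$

Write $q_a-q_0=2\sqrt{q_0}(\sqrt{q_a}-\sqrt{q_0})+(\sqrt{q_a}-\sqrt{q_0})^2$. The absolute value of the integral is then at most

$$2\mathsf h\,\|g_*-\mu(g)\|_{L^2(q_0)}+2\|g\|_\infty\mathsf h^2.$$

By (6.2), this $L^2$ norm differs from $\mathrm{Var}(\mu(g\,|\,Y^R))^{1/2}$ by $O(R^{-13})$. Finally, Taylor's formula and Proposition 2.3 give $\mu(\tau_{a\mathrm e}g)-\mu(g)=a\mu(\partial g)+O(a^2)$. Divide by $a$. □

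**Proof of Theorem 1.2.** Let $\mu\in\mathcal G(Q_R)$. Pass to a subsequence of its lattice spacings along which $\mu_\varepsilon^+$ converges. None of the constants above depends on this choice.

Put $R_k=100^k$. Fix a large $k_0$ depending on $g$, and let $N$ be maximal with $11R_N\leqslant R$. Construct the observations $Y^{R_k}$, $k_0\leqslant k\leqslant N$, with independent noises. Set

$$M_k=\mu(g\,|\,Y^{R_k},\dots,Y^{R_N}),\qquad M_{N+1}=\mu(g).$$

This is a reverse martingale, so

$$\sum_k\mathbb E(M_k-M_{k+1})^2\leqslant\|g\|_\infty^2.$$

Conditioning on $Y^{R_{k+1}},\dots,Y^{R_N}$ multiplies $\mu$ by a bounded, continuous, positive function of finitely many fields outside $Q_{50R_k}$. The same weight can be applied to the lattice approximations. The restriction of the conditioned measure therefore belongs to $\mathcal G(Q_{11R_k})$, along the same sequence of spacings. Applying (6.1) to it and averaging gives

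$$|\mu(\partial g)|\leqslant C_g\sqrt k\,\big(\mathbb E(M_k-M_{k+1})^2\big)^{1/2}+C_gk\,100^{-k}.$$

Multiply by $1/k$, sum over $k$, and use Cauchy–Schwarz. With $\Lambda=\sum_{k=k_0}^Nk^{-1}$, we obtain

$$\Lambda\,|\mu(\partial g)|\leqslant C_g(\sqrt\Lambda+1).$$

Since $\Lambda\geqslant c\log\log R$ for large $R$, this yields

$$|\mu(\partial g)|\leqslant C_g(\log\log R)^{-1/2}.$$

The bound holds for each coordinate direction. It also holds for every translate of $\mu$ by a vector of length at most $R/2$, because such a translate restricts to an element of $\mathcal G(Q_{R/2})$. Integrating along the segment from $0$ to $v$ proves (1.4). □

**Proof of Theorem 1.1.** Let $R\to\infty$ in (1.4). Observables determine a probability measure on $\mathscr D'(\mathbb R^3)$. □

## Appendix A Large-mass estimates

The fine structure of the counterterm enters the proof only through the following lemma.

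**Lemma A.1.** *If $T_0$ is large enough, then for $T_0\leqslant T\leqslant\varepsilon^{-1}$ there are kernels $G_T$ and $K_T$ on $\varepsilon\mathbb Z^3$, even in each coordinate, with $0\leqslant K_T\leqslant TG_T$ and the following properties. First,*

$$T\int G_T\leqslant1+CT^{-1/2},\qquad T\int G_T(x)\,e^{c\sqrt T|x|}\leqslant C,\qquad\int K_T\leqslant1-cT^{-1/4}. \tag{A.1}$$

*Second, $\|G_T\|_2\leqslant C$ and $0\leqslant\hat G_T(p)\leqslant C|p|^{-2}$. Third, in every cube and for all $k\geqslant0$,*

$$G_{T,0}(x,z)\leqslant G_T(x-z),\qquad m_T(Tk)\leqslant CT^{3/8}+K_T*k. \tag{A.2}$$

**Proof.** For $1\leqslant M\leqslant\varepsilon^{-1}$ we have $|r_\varepsilon(M)-r_\varepsilon(1)|\leqslant CM$. We can therefore choose $M$ with

$$M^2+r_\varepsilon(M)=r+r_\varepsilon+T,\qquad M^2=T+O(\sqrt T).$$

The field $M^{-1/2}\phi(\cdot/M)$ has unit mass, coupling $\bar\lambda=\lambda/M$ and lattice spacing $M\varepsilon\leqslant1$, with the corresponding counterterm (1.1).

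We consider this rescaled model on a torus, and send the size of the torus to infinity at fixed $\varepsilon$, along a subsequence. In this limit the torus version of the counterterm converges to (1.1). Let $S$ be the two-point function at zero field. For small $\bar\lambda$ we use three published estimates, all uniform in the spacing.

1. One has $\|S-C_1\|_1+\|S-C_1\|_\infty\leqslant C\bar\lambda$ ([BFS83]; see also [BD24, Section 4]).
2. For $f\geqslant0$, the skeleton inequality of [BFS83] bounds the fourth cumulant of $\phi(f)$ from above by
$$-6\bar\lambda\int(S*f)^4+C\bar\lambda^2\int(S*f)^2\,\big(S^2*(S*f)^2\big).$$
3. The log-Sobolev constant, and hence the spectral gap of the Langevin dynamic, is at least some $\gamma>0$, uniformly in the torus [BD24, Theorem 1.1(ii)].

Put $G_T(x)=MS(Mx)$. The first estimate, the infrared bound and Griffiths' inequality give all the claims about $G_T$, except for the exponential moment.

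*Exponential moment.* Let $\mathcal H$ be the Helffer–Sjöstrand operator on vector fields [HS94], so that $\mathrm{Cov}(\phi(f),\phi(f'))=\langle f,\mathcal H^{-1}f'\rangle$. The semigroup $e^{-\tau\mathcal H}$ preserves positivity, because the interaction is ferromagnetic. It decays at rate $\gamma$ on gradients, and in particular on the constant field $1$. Every bounded vector field is dominated by a multiple of $1$, so $\mathcal H\geqslant\gamma$.

Let $\theta$ be a function of the spatial variable with a small Lipschitz constant $\kappa$. Conjugation by $e^\theta$ affects only the Laplacian in $\mathcal H$, and lowers the real part of the quadratic form by at most $C\kappa^2$. Hence $\|e^\theta Se^{-\theta}\|_{L^2\to L^2}\leqslant2/\gamma$. Testing with indicators of unit cubes gives $\int S(x)e^{\kappa|x|/2}\leqslant C$. This is the second bound in (A.1).

*The kernel $K_T$.* Let $f$ be the indicator of a lattice cube of side between $1$ and $2$. By the Lee–Yang theorem [SG73; New75],

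$$W(h):=\log\langle e^{h\phi(f)}\rangle=\sum_j\log(1+h^2/y_j^2),\qquad y_j>0.$$

The first two estimates above give $\omega:=\sum_jy_j^{-4}=-W''''(0)/12\geqslant c\bar\lambda$. The function

$$W''(0)-\frac{W'(h)}h=\sum_j\frac{2h^2}{y_j^2(y_j^2+h^2)}$$

increases with $h>0$. At $h=\omega^{-1/4}\leqslant\min_jy_j$ it is at least $\sqrt\omega$. It is therefore at least $\sqrt{c\bar\lambda}$ at $h_0=(c\bar\lambda)^{-1/4}$.

Let $m$ and $S_{h_0}$ be the mean and the covariance in the uniform field $h_0$. Split this field as $h_0f+h_0(1-f)$, apply (2.1), and pair with $f$. This gives

$$\int S_{h_0}\leqslant\frac m{h_0}\leqslant\int S-\frac1{\int f}\Big(W''(0)-\frac{W'(h_0)}{h_0}\Big)\leqslant1-c\sqrt{\bar\lambda}.$$

Set $K_T(x)=TM\,S_{h_0}(Mx)$. Then $K_T\leqslant TG_T$ by GHS. The last bound in (A.1) follows, since $T/M^2=1+O(\bar\lambda)$.

To prove the second bound in (A.2), use Griffiths' inequality to replace the cube by the torus and to add the uniform field. Then apply the second inequality of (2.1). In the original units the uniform field produces the mean $M^{1/2}m\leqslant M^{1/2}h_0\leqslant CT^{3/8}$. □
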